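\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{op}[theorem]{Open Problem}

\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Existentially closed factors are not group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
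We prove that no existentially closed II$_1$ factor is a group von Neumann algebra or a group measure space algebra. More generally, an existentially closed factor is a crossed product by a countable group $\Gamma$ if and only if $\Gamma$ is amenable. This answers questions of Chifan, Drimbe and Ioana, of Goldbring, and of Kunnawalkam Elayavalli. We also show that every existentially closed factor contains $L(\mathbb F_2)$, and confirm the conjecture that none has a full II$_1$ tensor factor. The main ingredient is an uncertainty principle which prevents Fell absorption from being implemented inside a group von Neumann algebra.
\end{abstract}

\maketitle

\section{Introduction}

Murray and von Neumann discovered two ways of producing II$_1$ factors from a countable group $\Gamma$: the \emph{group von Neumann algebra} $L(\Gamma)$, and the \emph{group measure space algebra} $L^\infty(X)\rtimes\Gamma$ of a probability measure preserving action. Both are instances of the \emph{crossed product} $B\rtimes\Gamma$ of a trace preserving action. A basic problem in the subject is to decide which II$_1$ factors arise in these ways. Connes found the first factors which come from neither construction, by showing that they have no anti-automorphisms \cite{Co75}. Voiculescu proved that the free group factors have no Cartan subalgebras \cite{Vo96}. Popa's deformation/rigidity theory later supplied many more examples, see e.g.\ \cite{OP07,Io10,IPV10}. Recently, Fern\'andez Quero, Ioana and Tan constructed II$_1$ factors that are not crossed products by any infinite group \cite{FIT26}.

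In these results the factor either has few symmetries or has a ``rank one'' behavior. \emph{Existentially closed} factors \cite{GHS13,FGHS16} lie at the opposite extreme. These are the separable II$_1$ factors $M$ in which every system of equations solvable in an extension of $M$ has approximate solutions. They are McDuff, and every separable II$_1$ factor embeds into one of them. Their trivial bimodule weakly contains all other bimodules \cite{IT23}.

Chifan, Drimbe and Ioana asked whether some existentially closed factor is a group factor, and whether some existentially closed factor is not one \cite[Open Problems 8.1 and 8.2]{CDI22b}. They also conjectured that these factors have no Cartan subalgebras \cite[Conjecture 8.3]{CDI22b}. In the same spirit, Goldbring asked whether being a group factor is enforceable \cite[Question 3.19]{Go22}, and Kunnawalkam Elayavalli asked whether existentially closed groups give rise to existentially closed factors \cite[Section 4]{KE22}. The closest earlier result is \cite[Theorem 7.6]{CDI22b}, which rules out cocycle crossed products by groups that are not inner amenable. As $L(\Gamma)$ can be McDuff only if $\Gamma$ is inner amenable, it leaves all of these questions open.

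The main goal of this paper is to determine which groups can occur. We prove in Theorem \ref{main} that \emph{if $B\rtimes\Gamma$ is existentially closed, then $\Gamma$ is amenable and $B$ is not}. The action is arbitrary, and the crossed product may be twisted by a scalar $2$-cocycle. Every amenable group does occur. Consequently, \emph{no existentially closed factor is a group factor or a group measure space factor} (Corollary \ref{nogroup}). This answers the above questions on group factors. It also proves the Cartan conjecture for group measure space Cartan subalgebras, and in Theorem \ref{cartan} we prove it for Cartan subalgebras whose equivalence relation contains a free action of $\mathbb F_2$. We do not settle it for arbitrary Cartan subalgebras.

The proof rests on a new obstruction, presented in Section \ref{sec.unc}. Let $(z_s)$ be free Haar unitaries and let $(a_s)$ be unitaries commuting with them. By Fell absorption $(z_s)$ and $(z_sa_s)$ have the same distribution, so in an existentially closed factor some unitary $W$ approximately conjugates one tuple to the other. We take $a_s=\sum_j u_{g_j}\otimes p_{s,j}$, where the matrices $p_{s,j}$ come from orthonormal bases that satisfy an uncertainty principle. This forces the moduli of the Fourier coefficients of $W$ to overlap with their translates by the $g_j$, by an amount which depends only on $(z_s)$. Hence the group elements commuting with $(z_s)$ cannot be too non-amenable.

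To find such group elements we need a rigid copy of $L(\mathbb F_2)$ inside $M$ itself, and not only in its ultrapower. This is our second goal. In Section \ref{sec.T} we exhibit \emph{a property (T) factor which contains $L(\mathbb F_2)$ and embeds into every existentially closed factor}. The presence of $L(\mathbb F_2)$ was anticipated in \cite[Section 7]{CDI22b}. It also yields \cite[Conjecture 7.5]{CDI22b}: \emph{no existentially closed factor has a full II$_1$ tensor factor} (Theorem \ref{tensor}).

Some failure of Connes embeddability has to enter the proof. If the Connes Embedding Problem had a positive answer, then the hyperfinite II$_1$ factor would be an existentially closed group factor \cite{FGHS16}. Non-embeddable factors exist by \cite{JNVWY20}, and non-hyperlinear groups by \cite{ALT26}, but we need a statement which produces exact representations in an arbitrary II$_1$ factor. We follow the strategy of De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT20}, who combined stability with central extensions of $p$-adic lattices that are not residually finite. Conditional versions of this strategy for other metrics appear in \cite{Do23,GT24}, and the link between stability and expansion is developed in \cite{CL23}. The stability statement that we use is proved in full.

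\section{Preliminaries on von Neumann Algebras}

\subsection{Terminology}
For a tracial von Neumann algebra $(M,\tau)$ we write $\|x\|_2=\tau(x^*x)^{1/2}$. We denote by $\mathscr U(M)$ its unitary group and by $M^\omega$ its ultrapower along a free ultrafilter on $\mathbb N$. For a von Neumann subalgebra $B\subset M$, we denote by $E_B$ the trace preserving conditional expectation and by $\langle M,e_B\rangle$ the basic construction. A bounded sequence $(x_n)\subset M$ is \emph{central} if $\|[x_n,y]\|_2\to0$ for all $y\in M$. Unitaries $z_1,\dots,z_k$ are \emph{free Haar unitaries} if every nontrivial reduced word in them has trace zero.

Let $\Gamma\curvearrowright(B,\tau)$ be a trace preserving action of a countable group and let $\alpha\in Z^2(\Gamma,\mathbb T)$. The twisted crossed product $B\rtimes_\alpha\Gamma$ is generated by $B$ and unitaries $(u_g)_{g\in\Gamma}$ which implement the action and satisfy $u_gu_h=\alpha(g,h)u_{gh}$. If $B=\mathbb C$, we denote it by $L_\alpha(\Gamma)$.

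\subsection{Property (T) and intertwining}
Let $N$ be a II$_1$ factor with property (T). By \cite[Proposition 1]{CJ85} there is a finite set $S\subset N$ such that every tracial von Neumann algebra $M\supset N$ satisfies
\begin{equation}\label{gap}
\|x-E_{N'\cap M}(x)\|_2^2\leq\sum_{y\in S}\|[x,y]\|_2^2,\quad\text{for all }x\in M.
\end{equation}

We will use Popa's intertwining theorem \cite[Theorem 2.1]{Po03} in the following form. For $N,B\subset M$, write $N\prec_MB$ if $L^2(\langle M,e_B\rangle)$ has a nonzero $N$-central vector. In that case there are a projection $p\in N$ and a nonzero normal $*$-homomorphism $pNp\to B$.

\subsection{Existentially closed factors}
A separable tracial von Neumann algebra $M$ is \emph{existentially closed} if, for every separable tracial $\tilde M\supset M$, the diagonal embedding $M\subset M^\omega$ extends to a trace preserving embedding of $\tilde M$.

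\begin{lemma}\label{ec}
Let $M$ be existentially closed. Then the following hold:
\begin{enumerate}
\item $M$ is a McDuff II$_1$ factor. In particular, $M^t\cong M$ for all $t>0$.
\item Every separable tracial von Neumann algebra embeds into $M^\omega$.
\item There are $w_n\in\mathscr U(M)$ such that $(w_nxw_n^*)_n$ is central for every $x\in M$.
\item Let $z_1,\dots,z_k,y_1,\dots,y_k\in\mathscr U(M)$. Assume that both $(z_s)_s$ and $(z_sy_s)_s$ are free Haar unitaries. Then for every $\varepsilon>0$ there is $W\in\mathscr U(M)$ such that $\|y_sW-z_s^*Wz_s\|_2<\varepsilon$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2) see \cite{GHS13,FGHS16}. For (3), apply the definition to the crossed product of $M\ovt M$ by the flip. For (4), apply it to the HNN extension \cite{Ue05} associated with the trace preserving isomorphism $z_s\mapsto z_sy_s$.
\end{proof}

\begin{remark}\label{fell}
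Let $z_1,\dots,z_k$ be free Haar unitaries, with $k\geq2$, and let $Q$ be the factor they generate. Then $\tau(xy)=\tau(x)\tau(y)$ for $x\in Q$ and $y\in Q'\cap M$. Hence the hypothesis of (4) holds for all $y_1,\dots,y_k\in\mathscr U(Q'\cap M)$.
\end{remark}

\section{Property (T) Subfactors of Existentially Closed Factors}\label{sec.T}

This section is devoted to the following result. Only its statement is used later.

\begin{theorem}\label{rigid}
There are an icc property (T) group $\Lambda$ and $c\in Z^2(\Lambda,\mathbb T)$ such that the II$_1$ factor $N=L_c(\Lambda)$ contains $L(\mathbb F_\infty)$ and has the following property. If $M$ is a II$_1$ factor and $N$ embeds into $M^\omega$, then $N$ embeds into $M^t$ for some $t>0$.

In particular, $N$ embeds into every existentially closed factor.
\end{theorem}

\subsection{A twisted group factor}
Let $n\geq24$ and let $p$ be a large prime. Both will be fixed in the proof of Proposition \ref{improve}. We rely on two known results.
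\begin{itemize}
\item The group $\Sp_{2n}(\mathbb Q_p)$ has a cocompact lattice which admits a central extension by a finite cyclic group $Z$ that is not residually finite \cite[Section 5]{DGLT20}. This is a $p$-adic version of a theorem of Deligne.
\item Any lattice in $\Sp_{2n}(\mathbb Q_p)$ has finite amenable radical and finitely many unitary representations in each finite dimension. Each of its extremal characters is either supported on the amenable radical or finite dimensional \cite[Theorem A]{BBH23}.
\end{itemize}

Let $\Lambda$ be a torsion free subgroup of finite index in the first lattice. It has property (T). Its amenable radical is trivial, so it is icc. Its preimage $\tilde\Lambda$ in the extension is finitely generated and not residually finite. Thus the finite index subgroups of $\tilde\Lambda$ intersect in a nontrivial subgroup of $Z$. By Malcev's theorem, no finite dimensional representation of $\tilde\Lambda$ is faithful on $Z$. A faithful character of $Z$ therefore gives a normalized cocycle $c\in Z^2(\Lambda,\mathbb T)$ such that $\Lambda$ has no nonzero finite dimensional $c$-projective representation.

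Put $N=L_c(\Lambda)$, with canonical unitaries $(v_g)_{g\in\Lambda}$. This is a II$_1$ factor with property (T). By the Tits alternative $\Lambda$ contains $\mathbb F_\infty$, on which $c$ is a coboundary. So $L(\mathbb F_\infty)\subset N$.

\begin{lemma}\label{regular}
Let $\pi:\Lambda\to\mathscr U(P)$ be a $c$-projective representation into a tracial von Neumann algebra. Then $\pi(\Lambda)''\cong N$.
\end{lemma}

\begin{proof}
We must show that the character $\varphi(g)=|\tau(\pi(g))|^2$ equals $\delta_e$. Since $\Lambda$ has countably many extremal characters, $\varphi$ would otherwise dominate a positive multiple of a finite dimensional one. Then $\pi\otimes\bar\pi$, acting on the Hilbert--Schmidt operators on $L^2(P)$, has a nonzero finite dimensional invariant subspace. If $(T_i)$ is an orthonormal basis of it, then $\sum T_iT_i^*$ is a nonzero compact operator commuting with $\pi(\Lambda)$. One of its eigenspaces is a finite dimensional $c$-projective representation, a contradiction.
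\end{proof}

\subsection{Expansion in buildings}
Let $X$ be the Bruhat--Tits building of $\Sp_{2n}(\mathbb Q_p)$, see \cite{AB08}. It is a contractible simplicial complex. Each chamber (maximal simplex) has one vertex of each type $0,\dots,n$, and each face of codimension one lies in $p+1$ chambers. The link of a vertex of type $i$ is the join of the flag complexes of isotropic subspaces of the symplectic spaces $\mathbb F_p^{2i}$ and $\mathbb F_p^{2(n-i)}$. The group $\Lambda$ acts freely, preserves types, and has finitely many orbits of simplices.

\begin{notation}
Below, $Y$ is either $X$ or the link of a vertex of $X$. We write $\E$ for the average over a uniformly chosen chamber $\sigma$ of $Y$ and over vertices $x,y,z,\dots$ chosen uniformly and independently in $\sigma$. If $Y=X$, we only average $\Lambda$-invariant quantities, and $\sigma$ runs over the $\Lambda$-orbits of chambers. For a Hilbert space valued expression $F$ we put $\tn F=(\E\|F\|^2)^{1/2}$. For a set of types $I$, we denote by $\E_I$ the conditional expectation given the face of $\sigma$ of type $I$.

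The letter $C$ denotes \emph{absolute} constants, which may change from line to line. In particular, they do not depend on $n$ or $p$.
\end{notation}

The following is a form of Garland's method \cite{Ga73}.

\begin{lemma}\label{mixing}
Given $n$, for all large $p$ we have $\|\E_I\E_J-\E_{I\cap J}\|\leq1/n$, for every $Y$ and all sets of types $I,J$.
\end{lemma}

\begin{proof}
Let $P_i$ be the projection which averages over the vertex of type $i$, and put $Q_i=1-P_i$. The rank two residues are complete bipartite graphs, projective planes or generalized quadrangles of order $p$. Their spectra give $\|P_iP_j-P_i\wedge P_j\|\leq\beta:=\sqrt{2p}/(p+1)$. Hence $Q_iQ_j+Q_jQ_i\geq-\beta(Q_i+Q_j)$, and so $D_I=\sum_{i\notin I}Q_i$ satisfies $D_I^2\geq(1-n\beta)D_I$.

Since residues are connected, $\E_I$ is the projection onto $\ker D_I$. Thus, for large $p$, we have $\E_I=\phi(D_I)$, where $\phi(\lambda)=\max(1-2\lambda,0)$. For commuting projections $\phi(D_I)$ equals $\prod_{i\notin I}P_i$. As $\|[P_i,P_j]\|\leq2\beta$, approximating $\phi$ by polynomials shows that $\|\E_I-\prod_{i\notin I}P_i\|\to0$ as $p\to\infty$. The lemma follows.
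\end{proof}

From now on $p$ is as in Lemma \ref{mixing}. Thus, if Hilbert space valued functions $F,G$ depend only on the faces of types $I,J$, respectively, and $\E_{I\cap J}F=0$, then
\begin{equation}\label{decor}
|\E\langle F,G\rangle|\leq\tfrac1n\,\tn F\,\tn G.
\end{equation}

\subsection{Connections}
Fix a II$_1$ factor $M$ and put $\mathcal M=M\ovt\mathbb B(\ell^2)$. In the rest of this section $\|\cdot\|_2$ refers to the semifinite trace $\Tr$ of $\mathcal M$, which we extend to matrices over $\mathcal M$ without normalization.

Choose $\gamma_x\in\Lambda$, for every vertex $x$ of $X$, so that $\gamma_{gx}=g\gamma_x$. Put $\chi_g(x)=c(g,\gamma_x)$. The cocycle identity reads
\begin{equation}\label{cocycle}
\chi_g(hx)\chi_h(x)=c(g,h)\chi_{gh}(x).
\end{equation}

\begin{definition}
A \emph{kernel} on $Y$ is a family $k_{xy}\in\mathcal M\cap L^2(\mathcal M)$, indexed by pairs of equal or adjacent vertices, such that $k_{yx}=k_{xy}^*$. If $Y=X$ we also require that
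\begin{equation}\label{equiv}
k_{gx,gy}=\chi_g(x)\overline{\chi_g(y)}\,k_{xy},\quad\text{for all }g\in\Lambda.
\end{equation}
A \emph{connection} is a kernel $u$ such that every $u_{xx}$ is a projection and $u_{xy}u_{yx}=u_{xx}$. Its \emph{energy} is $\mathcal E(u)=\tn{u_{xy}u_{yz}-u_{xz}}^2$.
\end{definition}

By \eqref{cocycle}, a kernel on $X$ can be prescribed freely on representatives of the orbits of vertices and edges. For a connection, the \emph{curvature} $\|u_{xy}u_{yz}-u_{xz}\|_2$ is symmetric in $x,y,z$. We will correct a connection of small energy on $X$ to one of energy zero. We start with two lemmas.

\begin{lemma}\label{round}
Let $k$ be a kernel on $Y$ with $\|k_{xy}\|\leq3$. For every chamber $\sigma$, let $P\in\mathbb M_{n+1}(\mathcal M)$ be a projection of finite trace and let $w_x=w_xP\in\mathbb M_{1,n+1}(\mathcal M)$, $x\in\sigma$, be rows of norm at most $2$, all depending on $\sigma$. Assume that
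$$\tn{w_x^*w_x-P}\leq\varepsilon,\qquad\tn{k_{xy}-w_xw_y^*}\leq\varepsilon,\qquad\tn{k_{xx}-w_xw_x^*}\leq\varepsilon.$$
Then there is a connection $u$ on $Y$ with $\tn{u_{xy}-w_xw_y^*}\leq C\varepsilon$ and $\mathcal E(u)\leq C\varepsilon^2$.
\end{lemma}

\begin{proof}
Let $q,q'$ be projections of finite trace and $T\in q\mathcal Mq'$. The polar decomposition of $T$ gives
\begin{equation}\label{polar}
|\Tr q-\Tr q'|\leq\|TT^*-q\|_2^2+\|T^*T-q'\|_2^2.
\end{equation}
Moreover, if $\Tr q=\Tr q'$, then the polar part of $T$ extends to a partial isometry from $q'$ onto $q$ at distance at most $\|T^*T-q'\|_2$ from $T$.

The projection $q_x=1_{[1/2,\infty)}(k_{xx})$ is a nearest projection to $k_{xx}$. Since $w_xw_x^*$ and $w_x^*w_x$ have the same spectral distribution away from $0$, we get $\tn{q_x-w_xw_x^*}\leq C\varepsilon$. Hence $T_{xy}=q_xk_{xy}q_y$ satisfies
\begin{equation}\label{Txy}
\tn{T_{xy}-w_xw_y^*}\leq C\varepsilon\quad\text{and}\quad\tn{T_{xy}^*T_{xy}-q_y}\leq C\varepsilon.
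\end{equation}
By \eqref{polar}, $\E|\Tr q_x-\Tr q_y|\leq C\varepsilon^2$.

Let $D$ be a set of vertices, $\Lambda$-invariant if $Y=X$, with $\beta=\mathbb P(x\in D)\leq1/2$. Applying \eqref{decor} to pairs of distinct types gives $\mathbb P(x,y\in D)\leq\beta^2+2\beta/n$. Thus $\mathbb P(x\in D,\,y\notin D)\geq\beta/4$. Let $d$ be a median of $x\mapsto\Tr q_x$. Integrating the last inequality over the level sets of this function yields $\E|\Tr q_x-d|\leq C\varepsilon^2$.

So we may replace each $q_x$ by a smaller or larger projection of trace $d$, and \eqref{Txy} still holds. Put $u_{xx}=q_x$, and for $x\neq y$ let $u_{xy}$ be the extended polar part of $T_{xy}$. These choices are made once for each unoriented edge, and on orbit representatives if $Y=X$. Then $\tn{u_{xy}-w_xw_y^*}\leq C\varepsilon$. The bound on the energy follows from $w_xw_y^*w_yw_z^*-w_xw_z^*=w_x(w_y^*w_y-P)w_z^*$.
\end{proof}

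The next lemma says that links are simply connected in a quantitative sense which is uniform in $n$. Its proof uses cones and the restriction to three types, as in \cite{DD23,DDL24}.

\begin{lemma}\label{link}
Let $a$ be a connection on the link $Y$ of a vertex. Then there are a projection $e\in\mathcal M$ and partial isometries $b_x$ from $e$ onto $a_{xx}$ such that $\tn{a_{xy}-b_xb_y^*}^2\leq C\mathcal E(a)$.
\end{lemma}

\begin{proof}
One join factor of $Y$ consists of the isotropic subspaces of $\mathbb F_p^{2r}$, with $r\geq n/2$. Label its types by dimension. The triples $(i,j,l)$ with $2i\leq j$, $2j\leq l$ and $3l\leq r$ make up a proportion at least $1/C$ of all triples of types. By Markov's inequality we can fix such a triple for which the mean square curvature is at most $C\mathcal E(a)$ on the triangles of types $(i,j,l)$, $(i,j,*)$ and $(i,*,*)$. Here each $*$ is an independent uniform type.

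If $S\subset\mathbb F_p^{2r}$ is a subspace of dimension $d$, then a complement of the radical in $S^\perp$ is nondegenerate of dimension at least $2r-2d$. So $S^\perp$ contains an isotropic subspace of dimension $r-d$ which meets $S$ trivially. We call the isotropic subspaces of $S^\perp$ that meet $S$ trivially \emph{transverse} to $S$.

Let $Y_0$ be the graph spanned by the vertices of types $i$ and $j$. Given $x,x'$ of type $i$, choose $H\subset H'$ of dimensions $i$ and $j-i$, transverse to $x+x'$. Then $x,\,x+H',\,H,\,x'+H',\,x'$ is a path in $Y_0$. Fix a vertex $o$ of type $i$ and, for every $x\in Y_0$, a path $\ell_x$ of length $4$ or $5$ from $o$ to $x$.

An edge $xy$ of $Y_0$ forms with $\ell_x$ and $\ell_y$ a loop of length $10$. Its vertices span a subspace $S$ of dimension at most $5j$. Choose $H\subset H'\subset H''$ of dimensions $i$, $j-i$ and $l-j$, transverse to $S$. For each edge $x'\subset y'$ of the loop, the three triangles
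$$(x',\,y',\,y'+H''),\qquad(x',\,x'+H',\,y'+H''),\qquad(H,\,x'+H',\,y'+H'')$$
fill the pentagon $H,\,x'+H',\,x',\,y',\,y'+H''$. Thus the loop is filled by $30$ triangles of type $(i,j,l)$.

For $g\in\Sp_{2r}(\mathbb F_p)$, let $d_{gx}$ be the product of the values of $a$ along $g\ell_x$. It is a partial isometry from $e=a_{go,go}$ onto $a_{gx,gx}$. Then $\|a_{gx,gy}d_{gy}-d_{gx}\|_2$ is at most the sum of the curvatures of the $30$ translated triangles. The group $\Sp_{2r}(\mathbb F_p)$ is transitive on triangles of type $(i,j,l)$. By averaging we find a $g$ for which
$$\tn{a_{\sigma_i\sigma_j}d_{\sigma_j}-d_{\sigma_i}}^2\leq C\mathcal E(a),$$
where $\sigma_i$ denotes the vertex of $\sigma$ of type $i$.

Now put $F=a_{z\sigma_i}d_{\sigma_i}$ and $G=a_{z\sigma_j}d_{\sigma_j}$. Using the triangles of type $(i,j,*)$ we get $\tn{F-G}^2\leq C\mathcal E(a)$. Let $F_0,G_0$ be obtained by subtracting the conditional means given $z$. By \eqref{decor}, $|\E\langle F_0,G_0\rangle|\leq\frac1n\tn{F_0}\,\tn{G_0}$, and so $\tn{F_0}\leq2\tn{F-G}$. For each $z$, let $b_z$ be a value of $F$ closest to its conditional mean. Then $\tn{a_{z\sigma_i}d_{\sigma_i}-b_z}^2\leq C\mathcal E(a)$. Hence $\tn{b_xb_y^*-a_{x\sigma_i}a_{\sigma_iy}}^2\leq C\mathcal E(a)$, and the bound for triangles of type $(i,*,*)$ finishes the proof.
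\end{proof}

\subsection{Decreasing the energy}

\begin{proposition}\label{improve}
One can choose $n$, $p$ and $K>0$ such that the following holds. For every connection $u$ on $X$ there is a connection $u'$ on $X$ with $\mathcal E(u')\leq\frac12\mathcal E(u)$ and $\tn{u'_{xy}-u_{xy}}^2\leq K\mathcal E(u)$.
\end{proposition}

The idea is to replace $u$ on each chamber by its space of almost parallel sections. Evaluating sections at a vertex $x$ loses a subspace $f_x$. These subspaces are almost orthogonal for different vertices, so we can restore all of them at once using Lemma \ref{link}.

\begin{proof}
Put $\varepsilon=\mathcal E(u)$ and let $0<t<1/8$ be a parameter, on which the constants $C$ will not depend. We write $F\approx G$ if $\tn{F-G}^2\leq Ct\varepsilon$. If $F$ depends on $(\sigma,x,y)$, we denote by $\langle F\rangle$ its average over the chambers containing $x$ and $y$. This is the best approximation of $F$ by a function of $(x,y)$.

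\vskip 0.05in
\noindent\emph{Step 1: almost parallel sections.}
For a chamber $\sigma$, consider the self-adjoint contraction and the columns
$$U=\tfrac1{n+1}(u_{yz})_{y,z\in\sigma},\qquad V_x=\tfrac1{\sqrt{n+1}}(u_{yx})_{y\in\sigma}.$$
Then $V_x^*V_x=u_{xx}$ and $\E_xV_xV_x^*=U^2$, where $\E_x$ averages over $x\in\sigma$ only. Expanding the energy gives $\varepsilon=2\,\E\Tr(U^2-U^3)$. Thus $\int\phi\,d\nu=\E\Tr(\phi(U)U^2(1-U))$ defines a positive measure $\nu$ on $[-1,1]$ of mass $\varepsilon/2$.

Divide $[1-t,1-t/2]$ into $\lceil t^{-5}\rceil$ equal intervals. The interior $J$ of one of them has $\nu(J)\leq t^5\varepsilon$. Let $\theta$ be its midpoint, and put
$$P=1_{[\theta,1]}(U),\qquad w_x=V_x^*P.$$
We claim that, if $n$ is large enough in terms of $t$, then
\begin{equation}\label{local}
\tn{w_xw_y^*-\langle w_xw_y^*\rangle}^2\leq Ct^3\varepsilon\quad\text{and}\quad\tn{w_xw_x^*-\langle w_xw_x^*\rangle}^2\leq Ct^3\varepsilon.
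\end{equation}

Write $1_{[\theta,1]}(\lambda)=\lambda+\lambda(1-\lambda)\psi(\lambda)$, where $|\psi|\leq2/t$ and $\psi$ is continuous except at $\theta$. Choose a polynomial $\psi_0$ with $|\psi_0|\leq3/t$ on $[-1,1]$ and $|\psi_0-\psi|\leq t^2$ on $[-1,1]\setminus J$. Put $R(\lambda)=\lambda+\lambda(1-\lambda)\psi_0(\lambda)$. Then
$$\tn{P-R(U)}^2=\int|\psi-\psi_0|^2(1-\lambda)\,d\nu\leq Ct^3\varepsilon.$$
The polynomial $R$ can be taken from a finite list depending only on $t$, and $w_xw_y^*=V_x^*PV_y$. So it is enough to show that $F=V_x^*U^rV_y$ satisfies $\tn{F-\langle F\rangle}^2\leq C_r\varepsilon/n$, with $C_r$ depending only on $r$, and likewise for $y=x$.

Now $F-u_{xy}$ is the average, over tuples of types $\mathbf i=(i_0,\dots,i_r)$, of
$$F_{\mathbf i}=u_{x\sigma_{i_0}}u_{\sigma_{i_0}\sigma_{i_1}}\cdots u_{\sigma_{i_r}y}-u_{xy}.$$
By telescoping, the average of $\tn{F_{\mathbf i}}^2$ is at most $(r+1)^2\varepsilon$, also for $y=x$. If $\mathbf i$ and $\mathbf j$ have no common entry, then \eqref{decor}, applied in the link of $x$, shows that $F_{\mathbf i}-\langle F_{\mathbf i}\rangle$ and $F_{\mathbf j}-\langle F_{\mathbf j}\rangle$ have correlation at most $1/n$. Each $\mathbf i$ shares an entry with a proportion at most $(r+1)^2/n$ of the tuples $\mathbf j$. Expanding $\tn{F-\langle F\rangle}^2$ now proves \eqref{local}.

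Finally, $\tn{u_{xy}-V_x^*V_y}^2\leq\varepsilon$ and $\tn{V_x^*(1-P)V_y}^2=\E\Tr((1-P)U^4)\leq\varepsilon/t$. Hence
\begin{equation}\label{near}
\tn{u_{xy}-w_xw_y^*}^2\leq C\varepsilon/t.
\end{equation}

\vskip 0.05in
\noindent\emph{Step 2: the missing subspaces.}
The operators $h_x=P-w_x^*w_x$ are positive and $\E_xh_x=P(1-U^2)$. Therefore
\begin{equation}\label{holes}
\|\E_xh_x\|\leq2t\quad\text{and}\quad\E\Tr h_x\leq C\varepsilon.
\end{equation}
In particular $\E\Tr1_{[1/4,1/2]}(w_x^*w_x)\leq C\varepsilon$. So there is an interval $J'=[\theta',\theta'+t]\subset[1/4,1/2]$ with $\E\Tr1_{J'}(w_xw_x^*)\leq Ct\varepsilon$. Let $\phi(\lambda)=\lambda^{-1/2}1_{[\theta',1]}(\lambda)$, and define partial isometries and projections by
$$s_x=\phi(w_xw_x^*)w_x,\qquad f_x=P-s_x^*s_x.$$
Functional calculus gives $f_x\leq2h_x$ and $\|s_x-w_x\|_2^2\leq\Tr h_x$. Since $\tn{f_xf_y}^2=\E\Tr((\E_xf_x)^2)$, it follows from \eqref{holes} that
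\begin{equation}\label{orth}
f_xf_y\approx0\quad\text{and}\quad\E\Tr f_x\leq C\varepsilon.
\end{equation}

Outside $J'$, the function $\phi$ agrees with a $C/t$-Lipschitz function $\phi_0$ bounded by $2$. Functional calculus by $\phi_0$ is $C/t$-Lipschitz in $\|\cdot\|_2$. So \eqref{local} gives
$$\phi(w_xw_x^*)\approx\phi_0(w_xw_x^*)\approx\phi_0(\langle w_xw_x^*\rangle).$$
Using \eqref{local} again, we see that $s_xs_y^*$ agrees with a function of $(x,y)$ up to $\approx$, and similarly for $y=x$. Thus the contractions $k_{xy}=\langle s_xs_y^*\rangle$ satisfy
\begin{equation}\label{kernel}
s_xs_y^*\approx k_{xy}\quad\text{and}\quad s_xs_x^*\approx k_{xx}.
\end{equation}
Translating $(\sigma,x)$ by $g\in\Lambda$ conjugates $U$, $P$ and $f_x$ by $D=\operatorname{diag}(\chi_g(y))_{y\in\sigma}$, and replaces $s_x$ by $\chi_g(x)s_xD^*$. Hence $k$ satisfies \eqref{equiv}, and all the norms averaged above are $\Lambda$-invariant.

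\vskip 0.05in
\noindent\emph{Step 3: restoring the missing subspaces.}
In this step $v$ is a uniform vertex of $\sigma$, and $x,y$ are independent uniform vertices of $\sigma\setminus\{v\}$. This changes the previous estimates by a bounded factor. By \eqref{orth} and \eqref{kernel},
$$(s_xf_v)^*(s_xf_v)=f_v-f_vf_xf_v\approx f_v,\qquad s_xf_vs_y^*\approx k_{xy}-k_{xv}k_{vy},$$
and the second relation also holds for $y=x$.

For each $v$, apply Lemma \ref{round} on the link of $v$ to the kernel $k_{xy}-k_{xv}k_{vy}$, the projections $f_v$ and the rows $s_xf_v$. Then apply Lemma \ref{link}, and average over $v$. We obtain projections $e_v\in\mathcal M$ of finite trace and partial isometries $b_{xv}$ such that
\begin{equation}\label{bb}
b_{xv}^*b_{xv}=e_v\quad\text{and}\quad b_{xv}b_{yv}^*\approx s_xf_vs_y^*.
\end{equation}
As $\mathcal M$ is a II$_\infty$ factor, we may assume that $e_v\perp u_{vv}$. We make these choices for $v$ in a set of orbit representatives, and put $e_{gv}=e_v$ and $b_{gx,gv}=\chi_g(x)\overline{\chi_g(v)}b_{xv}$.

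Let $r_v$ be the average of $b_{yv}^*s_yf_v$ over $y\in\sigma\setminus\{v\}$. It is a contraction with $r_v=e_vr_vf_v$. Using \eqref{bb} and \eqref{orth} we get
\begin{align*}
s_xr_v^*&=\E_y\,s_xf_vs_y^*b_{yv}\approx b_{xv},\\
r_vr_v^*&=\E_x\,b_{xv}^*s_xr_v^*\approx e_v,\\
r_v^*r_v&\approx\E_x\E_y\,f_vs_x^*s_xf_vs_y^*s_yf_v\approx f_v,\\
r_xr_v^*&=r_xf_xf_vr_v^*\approx0.
\end{align*}
Put $\tilde w_v=s_v+r_v$. The two summands have orthogonal left supports and orthogonal right supports. Therefore
$$\tilde w_v^*\tilde w_v\approx P,\qquad\tilde w_v\tilde w_v^*\approx k_{vv}+e_v,\qquad\tilde w_x\tilde w_v^*\approx k_{xv}+b_{xv}+b_{vx}^*.$$
The last two right-hand sides define a kernel on $X$ bounded by $3$. Lemma \ref{round} provides a connection $u'$ with $\mathcal E(u')\leq Ct\varepsilon$ and $u'_{xy}\approx\tilde w_x\tilde w_y^*$, where $x,y$ are again uniform in $\sigma$. Since $\|\tilde w_x-w_x\|_2^2\leq C\Tr h_x$, relations \eqref{near} and \eqref{holes} give $\tn{u'_{xy}-u_{xy}}^2\leq C\varepsilon/t$.

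To conclude, we choose $t$ so that $Ct\leq1/2$, then $n$ as in Step 1, and then $p$ as in Lemma \ref{mixing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Fix $n,p$ as in Proposition \ref{improve} and assume that $N\subset M^\omega$. The unitaries $v_{\gamma_x}^*v_{\gamma_y}\in M^\omega$ satisfy \eqref{equiv} and have zero curvature. Lift them to sequences of unitaries in $M$ on the finitely many orbits of edges. Viewing $M$ as a corner of $\mathcal M$, we obtain connections $u$ of arbitrarily small energy with $\Tr u_{xx}=1$.

Iterating Proposition \ref{improve} produces a sequence of connections which is Cauchy in $\|\cdot\|_2$ at every vertex and edge. Its limit $a$ is a connection with $\mathcal E(a)=0$ and $\tn{a_{xy}-u_{xy}}^2\leq CK\mathcal E(u)$. If $\mathcal E(u)$ is small, then $a\neq0$.

Fix a vertex $o$ and put $e=a_{oo}\neq0$. Since $X$ is simply connected, the product $T_x$ of the values of $a$ along a path from $x$ to $o$ does not depend on the path. It satisfies $T_xT_x^*=e$, $T_x^*T_x=a_{xx}$ and $T_xa_{xy}=T_y$. By \eqref{equiv}, the unitary $\pi(g)=\chi_g(x)T_{gx}T_x^*\in e\mathcal Me$ does not depend on $x$. By \eqref{cocycle}, $\pi(g)\pi(h)=c(g,h)\pi(gh)$. Lemma \ref{regular} shows that $N$ embeds into $e\mathcal Me\cong M^{\Tr e}$.

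The last assertion of the theorem follows from Lemma \ref{ec}(1) and (2).
\end{proof}

\section{An Uncertainty Principle for Existentially Closed Factors}\label{sec.unc}

In this section we establish the obstruction on which our main result is based. We first record that a vector cannot be concentrated on few coordinates in many random bases at once. This is a weak form of the metric uncertainty relations of \cite{FHS13}, and we include the short proof.

\begin{lemma}\label{bases}
For every $k\geq2$ there is $\eta>0$ such that the following holds for all large $K$. There are partitions of unity $(p_{s,j})_{j=1}^K$, $1\leq s\leq k$, into rank one projections of $\mathbb M_K(\mathbb C)$ such that
$$\Big\|\sum_{s=1}^k\sum_{j\in I_s}p_{s,j}\Big\|\leq2,\quad\text{whenever }|I_1|,\dots,|I_k|\leq\eta K.$$
\end{lemma}

\begin{proof}
Use $k$ independent Haar random orthonormal bases. Put $d=\lfloor\eta K\rfloor$ and $p_{s,I}=\sum_{j\in I}p_{s,j}$. Two independent uniform unit vectors of $\mathbb C^K$ have inner product of modulus larger than $1/(2k)$ with probability $(1-1/(4k^2))^{K-1}$. The unit sphere of $\mathbb C^d$ has a $1/4$-net with at most $9^{2d}$ points. So the probability that $\|p_{s,I}\,p_{s',I'}\|>1/k$ for some $s\neq s'$ and $|I|=|I'|=d$ is at most
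$$k^2\binom Kd^29^{4d}\Big(1-\frac1{4k^2}\Big)^{K-1}.$$
If $\eta$ is small, this tends to $0$ as $K\to\infty$. Outside this event, $\|\sum_sp_{s,I_s}\|$, which equals the norm of the block matrix $(p_{s,I_s}p_{s',I_{s'}})_{s,s'}$, is at most $2$.
\end{proof}

\begin{notation}\label{coord}
Let $M$ be a separable II$_1$ factor and $\mathcal G<\mathscr U(M)$ a subgroup with $\mathcal G''=M$. Let $\mathcal A=L^\infty(\Omega)\subset\mathbb B(L^2(M))$ be an abelian von Neumann algebra normalized by the left and right multiplications by elements of $\mathcal G$. Denote by $\kappa(g)$ and $\kappa'(g)$ the corresponding Koopman unitaries on $L^2(\Omega)$.

We let $\mathcal A$ act on the first leg of $L^2(M\otimes\mathbb M_K(\mathbb C))$. For a vector $\xi$ in this space, let $m(\xi)\in L^2(\Omega)_+$ be its pointwise norm in the direct integral decomposition over $\Omega$. Thus $\langle f\xi,\xi\rangle=\int f\,m(\xi)^2$ for $f\in\mathcal A$, and
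\begin{gather*}
m(g\xi)=\kappa(g)m(\xi),\qquad m(\xi g)=\kappa'(g)m(\xi),\\
m(\xi+\zeta)\leq m(\xi)+m(\zeta),\qquad|\langle\xi,\zeta\rangle|\leq\langle m(\xi),m(\zeta)\rangle.
\end{gather*}
\end{notation}

The main example is $M=B\rtimes_\alpha\Gamma$ with $\mathcal G=\{bu_g:b\in\mathscr U(B),\,g\in\Gamma\}$. Here $\mathcal A=\ell^\infty(\Gamma)$ is generated by the projections $e_g=u_ge_Bu_g^*$. Then $\kappa(u_g)=\lambda(g)$ is the left regular representation, and $m(\xi)$ lists the norms of the Fourier coefficients of $\xi$.

\begin{theorem}\label{key}
Assume Notation \ref{coord} and that $M$ is existentially closed. Let $k=200$, let $z_1,\dots,z_k\in M$ be free Haar unitaries, and put $Q=\{z_1,\dots,z_k\}''$. Then there is $\delta>0$ such that
$$\Big\|\frac1K\sum_{j=1}^K\kappa(g_j)\Big\|\geq\delta$$
for every $K\geq1$ and all $g_1,\dots,g_K\in\mathcal G$ which satisfy one of the following conditions:
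\begin{enumerate}
\item $\frac1K\sum_j\|g_j-E_{Q'\cap M}(g_j)\|_2^2\leq10^{-4}$;
\item the $z_s$, together with the distinct elements among the $g_j$, are free Haar unitaries.
\end{enumerate}
\end{theorem}

\begin{proof}
By Kaplansky's density theorem there are contractions $x_s=\sum_hc_{s,h}h$ in the linear span of $\mathcal G$ with $\|x_s-z_s\|_2\leq1/20$. The operator $T_s=\sum_{h,h'}|c_{s,h}c_{s,h'}|\,\kappa(h^*)\kappa'(h')$ preserves positivity, and
\begin{equation}\label{tame}
m(x_s^*\xi x_s)\leq T_s\,m(\xi),\quad\text{for all }\xi.
\end{equation}
Let $\eta$ be given by Lemma \ref{bases}. We will show that $\delta=\eta/(2\max_s\|T_s\|)$ works.

Repeating the list $g_1,\dots,g_K$, we may assume that $K$ is large. Let $p_{s,j}$ be as in Lemma \ref{bases}. In case (1), extend the polar part of $E_{Q'\cap M}(g_j)$ to a unitary $y_j\in Q'\cap M$. Then $\|g_j-y_j\|_2^2\leq2\|g_j-E_{Q'\cap M}(g_j)\|_2^2$. In case (2), put $y_j=g_j$. Define unitaries in $\tilde M=M\otimes\mathbb M_K(\mathbb C)$ by
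$$a_s=\sum_jy_j\otimes p_{s,j},\qquad b_s=\sum_jg_j\otimes p_{s,j}.$$
For the normalized trace of $\tilde M$ we have $\|a_s-b_s\|_2\leq1/20$.

The elements $z_sa_s$ are free Haar unitaries. In case (1) this is Remark \ref{fell}. In case (2), evaluate a nontrivial reduced word at $(z_sa_s)_s$. Its matrix entries are linear combinations of elements of the free group generated by the $z_s$ and the $g_j$. Each of these elements is sent to the given word by the retraction which kills the $g_j$, so it has trace zero.

Since $\tilde M\cong M$ is existentially closed, Lemma \ref{ec}(4) gives $W\in\mathscr U(\tilde M)$ with $\|a_sW-z_s^*Wz_s\|_2\leq1/20$ for all $s$. Hence
\begin{equation}\label{intertw}
\|b_sW-x_s^*Wx_s\|_2\leq1/5,\quad\text{for all }s.
\end{equation}

Next, we discard the part of $W$ which is concentrated on few values of $j$. Put
$$\Omega_{s,j}=\Big\{m(p_{s,j}W)^2\leq\frac{m(W)^2}{\eta K}\Big\}\subset\Omega,\qquad\xi_s=\sum_j1_{\Omega_{s,j}}\,p_{s,j}W.$$
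Since $\sum_jm(p_{s,j}W)^2=m(W)^2$, the set $I_s(\upsilon)=\{j:\upsilon\notin\Omega_{s,j}\}$ has at most $\eta K$ elements for almost every $\upsilon\in\Omega$. Partition $\Omega$ according to the value of $(I_s(\upsilon))_s$. As $\mathcal A$ commutes with the $p_{s,j}$, we can apply Lemma \ref{bases} on each piece, and we get $\sum_s\|W-\xi_s\|_2^2\leq2$.

Fix $s$ such that $\xi=\xi_s$ satisfies $\|W-\xi\|_2\leq1/10$. Since $\xi\perp W-\xi$, we have $99/100\leq\|\xi\|_2^2\leq1$. By \eqref{intertw}, $\|b_s\xi-x_s^*\xi x_s\|_2\leq2/5$. Thus $|\langle b_s\xi,x_s^*\xi x_s\rangle|\geq1/2$.

On the other hand, the projections $p_{s,j}$ commute with $M$, and by construction $m(p_{s,j}\xi)\leq(\eta K)^{-1/2}m(W)$. Using \eqref{tame} we obtain
\begin{align*}
\frac12&\leq\sum_j\big|\langle g_j\,p_{s,j}\xi,\;x_s^*(p_{s,j}\xi)x_s\rangle\big|\\
&\leq\frac1{\eta K}\sum_j\langle\kappa(g_j)m(W),\,T_s\,m(W)\rangle\leq\frac{\|T_s\|}\eta\,\Big\|\frac1K\sum_j\kappa(g_j)\Big\|.\qedhere
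\end{align*}
\end{proof}

\section{Indecomposability Results for Existentially Closed Factors}

We are now ready to prove our main result. Theorem \ref{key} requires group elements that almost commute with a fixed copy of $L(\mathbb F_k)$. We find them by applying the transfer of rigidity technique of Popa and Vaes \cite{PV09} to the subfactor given by Theorem \ref{rigid}. To accommodate the cocycle we use the comultiplication from \cite{Io10}.

\begin{theorem}\label{main}
Let $\Gamma\curvearrowright(B,\tau)$ be a trace preserving action of a countable group and let $\alpha\in Z^2(\Gamma,\mathbb T)$. If $M=B\rtimes_\alpha\Gamma$ is existentially closed, then $\Gamma$ is amenable and $B$ is non-amenable.
\end{theorem}

\begin{proof}
By Theorem \ref{rigid} we may assume that $N=L_c(\Lambda)\subset M$.

\begin{claim}\label{claim}
$N\prec_MB$.
\end{claim}

\noindent\emph{Proof of the claim.}
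For $h\in\Lambda$, define a probability measure on $\Gamma$ by $\mu_h(g)=\|E_B(v_hu_g^*)\|_2^2$. Consider the embedding
$$\Delta:M\to M\ovt M^{\rm op}\ovt M,\qquad\Delta(bu_g)=bu_g\otimes(u_g^*)^{\rm op}\otimes u_g.$$
For $x\in M$ we have
$$\|[\Delta(v_h),1\otimes1\otimes x]\|_2^2=\sum_g\mu_h(g)\|[u_g,x]\|_2^2.$$
Let $(w_n)$ be as in Lemma \ref{ec}(3) and $S\subset N$ as in \eqref{gap}. For $y\in S$, the sequence $1\otimes1\otimes w_nyw_n^*$ is central in $M\ovt M^{\rm op}\ovt M$. By \eqref{gap}, its distance to the relative commutant of $\Delta(N)$ tends to $0$. So we can fix $n$ such that
$$\sum_g\mu_h(g)\sum_{y\in S}\|[u_g,w_nyw_n^*]\|_2^2\leq10^{-5},\quad\text{for all }h\in\Lambda.$$
Choose free Haar unitaries $z_1,\dots,z_{200}\in w_nNw_n^*$. Let $Q$ and $\delta$ be as in Theorem \ref{key}, for $\mathcal A=\ell^\infty(\Gamma)$. Applying \eqref{gap} to $w_nNw_n^*\supset Q$ yields
\begin{equation}\label{transfer}
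\sum_g\mu_h(g)\|u_g-E_{Q'\cap M}(u_g)\|_2^2\leq10^{-5},\quad\text{for all }h\in\Lambda.
\end{equation}

Assume by contradiction that $N\nprec_MB$. Make $\mathcal H=L^2(M)\otimes\ell^2(\Gamma)$ into an $M$-bimodule by letting $bu_g\cdot(\xi\otimes\zeta)\cdot x=bu_g\xi x\otimes\lambda(g)\zeta$. The map $e_B\mapsto1\otimes\delta_e$ identifies $L^2(\langle M,e_B\rangle)$ with $\mathcal H$. Hence the unitary representation $\pi(h)\xi=v_h\cdot\xi\cdot v_h^*$ of $\Lambda$ on $\mathcal H$ has no nonzero invariant vectors. Since $\Lambda$ has property (T), there is a probability measure $\nu$ on $\Lambda$ with $\|\pi(\nu)\|<\delta/2$.

The compression of $\pi(h)$ to $1\otimes\ell^2(\Gamma)$ is $\sum_g\mu_h(g)\lambda(g)$. Therefore $\mu=\sum_h\nu(h)\mu_h$ satisfies $\|\lambda(\mu)\|<\delta/2$. Moreover, \eqref{transfer} holds with $\mu$ in place of $\mu_h$. Approximate $\mu$ in $\ell^1(\Gamma)$ by a measure of the form $\frac1K\sum_j\delta_{g_j}$. If the approximation is good enough, then the unitaries $u_{g_j}$ satisfy condition (1) of Theorem \ref{key}, while $\|\frac1K\sum_j\lambda(g_j)\|<\delta$. This is a contradiction. \hfill$\blacksquare$

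\vskip 0.05in
By Claim \ref{claim} there are a nonzero projection $q\in B$ and a subfactor $N_0\subset qBq$ isomorphic to a corner of $N$. In particular, $B$ is non-amenable. The factor $N_0$ has property (T). It also contains $L(\mathbb F_\infty)$, since $L(\mathbb F_\infty)$ is isomorphic to its nonzero corners \cite{Ra92}. Note that $qMq\cong M$ is existentially closed.

Put $P=N_0'\cap qMq$ and $\mathcal N=q\langle M,e_B\rangle q$. Let $\mathcal P\subset\mathcal N$ be the von Neumann algebra generated by $P$ and the projections $qe_g$, $g\in\Gamma$. Since $N_0\subset qBq$, the algebra $\mathcal P$ commutes with $N_0$, and the Fourier components of an element of $P$ belong to $P$. Hence the elements $ye_g$, with $y\in P\cap Bu_h$ and $g,h\in\Gamma$, span a weakly dense $*$-subalgebra of $\mathcal P$. So the canonical trace $\Tr$ of the basic construction is semifinite on $\mathcal P$, and there is a $\Tr$-preserving conditional expectation $\Phi:\mathcal N\to\mathcal P$. Since $\Tr(xye_g)=\tau(xy)$, we have $\Phi(x)=E_P(x)$ for $x\in qMq$.

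Let $y_1,\dots,y_k\in\mathscr U(P)$, with $k\geq2$, and let $\varepsilon>0$. Choose free Haar unitaries $z_1,\dots,z_k\in N_0$. By Lemma \ref{ec}(4) and Remark \ref{fell} there is $W\in\mathscr U(qMq)$ with $\|y_sW-z_s^*Wz_s\|_2<\varepsilon\|q\|_2$ for all $s$. The vectors $z_s^*Wz_s$ and $W$ define the same functional on $\mathcal P$, because $\mathcal P$ commutes with the left and right multiplications by $z_s$. Thus the state $T\mapsto\tau(q)^{-1}\langle\Phi(T)W,W\rangle$ on $\mathcal N$ is invariant under each $\operatorname{Ad}(y_s)$ up to $2\varepsilon$. Its restriction to $qMq$ is the normalized trace. Taking a weak$^*$ limit, we get a $P$-central state $\varphi$ on $\mathcal N$ whose restriction to $qMq$ is the normalized trace.

Now let $w_n\in\mathscr U(qMq)$ be given by Lemma \ref{ec}(3). By \eqref{gap} we have $\|w_nxw_n^*-E_P(w_nxw_n^*)\|_2\to0$ for all $x\in qMq$. By the Cauchy--Schwarz inequality, any weak$^*$ limit point $\psi$ of the states $\varphi\circ\operatorname{Ad}(w_n)$ is $qMq$-central. Choose finitely many partial isometries $r_i\in Mq$ with $\sum_ir_ir_i^*=1$. Then $T\mapsto\sum_i\psi(r_i^*Tr_i)$ is a nonzero $M$-central positive functional on $\langle M,e_B\rangle$. Its restriction to $\ell^\infty(\Gamma)$ is a positive multiple of a left invariant mean. Hence $\Gamma$ is amenable.
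\end{proof}

\begin{remark}
Theorem \ref{main} is optimal. If $\Gamma$ is amenable and acts outerly on the hyperfinite II$_1$ factor $R$, then $R\rtimes\Gamma\cong R$ by \cite{Co76}. So every existentially closed factor satisfies $M\cong M\ovt R\cong(M\ovt R)\rtimes\Gamma$.
\end{remark}

Taking $B$ amenable in Theorem \ref{main} gives the following.

\begin{corollary}\label{nogroup}
No existentially closed factor is isomorphic to a group von Neumann algebra $L(\Gamma)$, to a twisted group von Neumann algebra $L_\alpha(\Gamma)$, or to a group measure space algebra $L^\infty(X)\rtimes\Gamma$.
\end{corollary}

In particular, the von Neumann algebra of an existentially closed group is never existentially closed. Also, being existentially closed is an enforceable property (see \cite{Go22}). So it is enforceable \emph{not} to be a group factor, and \cite[Question 3.19]{Go22} has a negative answer.

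The second condition in Theorem \ref{key} applies to Cartan subalgebras that need not come from a free action.

\begin{theorem}\label{cartan}
Let $A$ be a Cartan subalgebra of a separable II$_1$ factor $M$. If the associated equivalence relation $\mathcal R$ contains the orbits of an essentially free action of $\mathbb F_2$, then $M$ is not existentially closed.
\end{theorem}

\begin{proof}
By \cite{FM77} we have $L^2(M)=L^2(\mathcal R)$, and Notation \ref{coord} applies to the normalizer $\mathcal G$ of $A$ and to $\mathcal A=L^\infty(\mathcal R)$. Lift free generators of $\mathbb F_\infty<\mathbb F_2$ to unitaries $z_1,\dots,z_{200},g_1,g_2,\ldots\in\mathcal G$. As the action is free, these are free Haar unitaries, and $\kappa$ restricts to a multiple of the regular representation of $\mathbb F_\infty$. Thus $\|\frac1K\sum_{j=1}^K\kappa(g_j)\|\leq2/\sqrt K$ for all $K$. By Theorem \ref{key}, $M$ is not existentially closed.
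\end{proof}

We end this section by proving \cite[Conjecture 7.5]{CDI22b}. It was established in \cite[Theorem 7.1]{CDI22b} for a class of inductive limits of property (T) factors.

\begin{theorem}\label{tensor}
Let $M=A\ovt B$ be existentially closed, where $A$ and $B$ are II$_1$ factors. If $A$ contains $L(\mathbb F_2)$, then $B$ is hyperfinite. In all cases, $B$ is not full.
\end{theorem}

\begin{proof}
Assume that $L(\mathbb F_2)\subset A$. Let $y_1,\dots,y_k\in\mathscr U(B)$, with $k\geq2$, and let $\varepsilon>0$. Choose free Haar unitaries $z_1,\dots,z_k\in A$ and let $W$ be given by Lemma \ref{ec}(4). The left and right multiplications by $z_s$ commute with $1\otimes\mathbb B(L^2(B))$. So the state $T\mapsto\langle(1\otimes T)W,W\rangle$ on $\mathbb B(L^2(B))$ is invariant under each $\operatorname{Ad}(y_s)$ up to $2\varepsilon$. A weak$^*$ limit of such states is a hypertrace, and thus $B$ is hyperfinite \cite{Co76}.

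If $B$ were full, then $A$ would be existentially closed by \cite[Theorem 7.9]{CDI22b}. By Theorem \ref{rigid}, $A$ would contain $L(\mathbb F_2)$. Then $B$ would be hyperfinite, a contradiction.
\end{proof}

\section{Open Problems and Final Comments}

The conjecture that existentially closed factors have no Cartan subalgebras remains open in general. By Corollary \ref{nogroup} and Theorem \ref{cartan}, a counterexample cannot be of group measure space type, and its equivalence relation must be non-amenable without containing a free action of $\mathbb F_2$. Theorem \ref{key} holds for all Cartan subalgebras. What is missing is a substitute for the embedding $\Delta$ in Claim \ref{claim}. The same difficulty arises for cocycles that are not scalar.

\begin{op}
Does Theorem \ref{main} hold for cocycle actions with $\mathscr U(B)$-valued cocycles?
\end{op}

Our argument applies existential closedness to equations whose coefficients are group elements. It therefore says nothing about embeddings into group factors. The following weakens a question from \cite[Remark 1.1]{CDI22a}.

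\begin{op}
Does every separable II$_1$ factor embed into an ultrapower of a group von Neumann algebra?
\end{op}

\begin{thebibliography}{JNVWY20}

\bibitem[AB08]{AB08} P. Abramenko, K. Brown, \emph{Buildings: theory and applications}, Grad. Texts in Math. 248, Springer, 2008.

\bibitem[ALT26]{ALT26} V. Alekseev, J. Liu, A. Thom, \emph{Spectral gap, internality of relative commutants, and non-hyperlinear groups}, arXiv:2609.37761.

\bibitem[BBH23]{BBH23} U. Bader, R. Boutonnet, C. Houdayer, \emph{Charmenability of higher rank arithmetic groups}, Ann. H. Lebesgue 6 (2023).

\bibitem[CL23]{CL23} M. Chapman, A. Lubotzky, \emph{Stability of homomorphisms, coverings and cocycles I: equivalence}, preprint, 2023.

\bibitem[CDI22a]{CDI22a} I. Chifan, D. Drimbe, A. Ioana, \emph{Embedding universality for II$_1$ factors with property (T)}, arXiv:2205.07442.

\bibitem[CDI22b]{CDI22b} I. Chifan, D. Drimbe, A. Ioana, \emph{Tensor product indecomposability results for existentially closed factors}, arXiv:2208.00259.

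\bibitem[Co75]{Co75} A. Connes, \emph{Sur la classification des facteurs de type II}, C. R. Acad. Sci. Paris 281 (1975).

\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem[CJ85]{CJ85} A. Connes, V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. 17 (1985).

\bibitem[DGLT20]{DGLT20} M. De Chiffre, L. Glebsky, A. Lubotzky, A. Thom, \emph{Stability, cohomology vanishing, and nonapproximable groups}, Forum Math. Sigma 8 (2020).

\bibitem[DD23]{DD23} Y. Dikstein, I. Dinur, \emph{Coboundary and cosystolic expansion without dependence on dimension or degree}, preprint, 2023.

\bibitem[DDL24]{DDL24} Y. Dikstein, I. Dinur, A. Lubotzky, \emph{Low acceptance agreement tests via bounded-degree symplectic HDXs}, Proceedings of FOCS 2024.

\bibitem[FGHS16]{FGHS16} I. Farah, I. Goldbring, B. Hart, D. Sherman, \emph{Existentially closed II$_1$ factors}, Fund. Math. 233 (2016).

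\bibitem[FHS13]{FHS13} O. Fawzi, P. Hayden, P. Sen, \emph{From low-distortion norm embeddings to explicit uncertainty relations and efficient information locking}, J. ACM 60 (2013).

\bibitem[FM77]{FM77} J. Feldman, C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras II}, Trans. Amer. Math. Soc. 234 (1977).

\bibitem[FIT26]{FIT26} A. Fern\'andez Quero, A. Ioana, H. Tan, \emph{A class of II$_1$ factors without non-trivial crossed product decompositions}, arXiv:2606.31929.

\bibitem[Ga73]{Ga73} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).

\bibitem[GT24]{GT24} L. Gohla, A. Thom, \emph{High-dimensional expansion and soficity of groups}, arXiv:2403.09582.

\bibitem[Go22]{Go22} I. Goldbring, \emph{Model theory and ultrapower embedding problems in operator algebras}, arXiv:2210.01223.

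\bibitem[GHS13]{GHS13} I. Goldbring, B. Hart, T. Sinclair, \emph{The theory of tracial von Neumann algebras does not have a model companion}, J. Symb. Log. 78 (2013).

\bibitem[Io10]{Io10} A. Ioana, \emph{W$^*$-superrigidity for Bernoulli actions of property (T) groups}, J. Amer. Math. Soc. 24 (2011).

\bibitem[IPV10]{IPV10} A. Ioana, S. Popa, S. Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. 178 (2013).

\bibitem[IT23]{IT23} A. Ioana, H. Tan, \emph{Existential closedness and the structure of bimodules of II$_1$ factors}, arXiv:2306.00474.

\bibitem[JNVWY20]{JNVWY20} Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, \emph{MIP$^*$=RE}, arXiv:2001.04383.

\bibitem[KE22]{KE22} S. Kunnawalkam Elayavalli, \emph{Remarks on the diagonal embedding and strong 1-boundedness}, arXiv:2210.03783.

\bibitem[OP07]{OP07} N. Ozawa, S. Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).

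\bibitem[Po03]{Po03} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups I}, Invent. Math. 165 (2006).

\bibitem[PV09]{PV09} S. Popa, S. Vaes, \emph{Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity}, Invent. Math. 182 (2010).

\bibitem[Ra92]{Ra92} F. R\u adulescu, \emph{The fundamental group of the von Neumann algebra of a free group with infinitely many generators is $\mathbb R_+\setminus\{0\}$}, J. Amer. Math. Soc. 5 (1992).

\bibitem[Ue05]{Ue05} Y. Ueda, \emph{HNN extensions of von Neumann algebras}, J. Funct. Anal. 225 (2005).

\bibitem[Vo96]{Vo96} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III}, Geom. Funct. Anal. 6 (1996).

\end{thebibliography}

\end{document}
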